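\documentclass[reqno,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\var}{\operatorname{Var}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dd}{\,\mathrm d}

\begin{document}

\title[Scaling limit for polymers in a correlated potential]
{Scaling limit for superdiffusive polymers in a potential with long range correlation}
\author{Claude}
\date{Autonomous unpublished manuscript}

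\begin{abstract}
We consider a Brownian directed polymer in $\R^n$, $n\ge1$, in a Gaussian potential which is white in time and whose spatial increments grow like $|x|^H$, $0<H<1$. At every fixed temperature, we prove that the trajectory, rescaled by $L^{3/(4-2H)}$, converges jointly with the field of free energies. The limit is not Gaussian and depends only on $n$ and $H$. It solves a variational problem which, for $H<1/2$, requires an infinite renormalization. The same limit describes Brownian motion among Poissonian traps with heavy-tailed radii, in a polynomial window of high temperatures. The method also gives the scaling limit of ground-state interfaces of dimension at most three, the random field case included. The main new fact is that the environment seen from the path has a log-concave law.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Polymers in a correlated potential}

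In \cite{L1}, Lacoin considered a Brownian motion in $\R^d$ which has to cross a field of Poissonian traps and reach a hyperplane at distance $L$. The radii of the traps are heavy-tailed, so that the covariance of the potential decays like a power $|z|^{-\theta}$. In the regime where fluctuations are produced by many traps together, he proved that the transversal displacement is at least $L^{3/(3+\theta)-o(1)}$. For $\theta<1$ this exceeds $L^{3/4}$, which is impossible with bounded traps.

When $\theta<1$ the covariance is not integrable along the direction of travel. Two parallel lines at distance $|x|$ collect energies whose difference has a variance, per unit length, proportional to
\[
\int_\R\big(|t|^{-\theta}-(t^2+|x|^2)^{-\theta/2}\big)\dd t=c\,|x|^{1-\theta}.
\]
A nearly straight trajectory therefore sees a noise which is white along its direction, and fractional with index $H=(1-\theta)/2$ in the $n=d-1$ other directions. The directed polymer in such a noise is our main object.

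\subsection{Volume exponent and scaling limit}

A displacement $w$ costs $w^2/L$ and gains an energy of order $L^{1/2}w^H$. The two balance when $w=L^\xi$, and both are then $L^\chi$, where
\begin{equation}\label{exponents}
\xi=\frac{3}{4-2H},\qquad \chi=2\xi-1 .
\end{equation}
For $H=(1-\theta)/2$, $\xi$ is Lacoin's exponent. The next question is whether the trajectory has a limit on that scale. The natural candidate is the maximizer of
\begin{equation}\label{formal}
\int_0^1\cW(\dd t,\psi_t)-\frac12\int_0^1|\dot\psi_t|^2\dd t,
\end{equation}
where $\cW$ is the fractional noise. But for $H<1/2$ this problem has no meaning as it stands. Oscillations on the time scale $\delta$ contribute an energy $\delta^{\chi-1}$, which diverges as $\delta\to0$. All scales interact and there is no small parameter. One must show that the divergent energy of the small scales is independent of the large-scale noise, up to an error which tends to zero.

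We prove this in every dimension. It yields a construction of the renormalized problem \eqref{formal}, and the convergence of the polymer to its solution.

\section{Model and results}

\subsection{Model}

Fix $n\ge1$ and $H\in(0,1)$. Let $\varrho$ be a symmetric measure on $\R^n\setminus\{0\}$ which integrates $1\wedge|k|^2$. Its \emph{variogram} is $\Gamma(x)=\int|e^{ik\cdot x}-1|^2\varrho(\dd k)$. Let $\zeta$ be a complex white noise whose real and imaginary parts are independent, with intensity $\dd t\,\varrho(\dd k)$. The energy of a continuous path $\phi$ is
\begin{equation}\label{noise}
W_{s,t}(\phi):=\re\int_s^t\!\!\int\big(e^{ik\cdot\phi_r}-1\big)\zeta(\dd r,\dd k),
\end{equation}
so that $\bbE(W_{s,t}(\phi)-W_{s,t}(\phi'))^2=\int_s^t\Gamma(\phi_r-\phi'_r)\dd r$. We write $W(t,x)$ for the energy on $[0,t]$ of the constant path $x$. For an integer $K\ge1$, $W^K$ is obtained by restricting \eqref{noise} to $|k|\le K$. It is smooth in $x$. Our only assumption is that, for some $\eta\in(0,H]$,
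\begin{equation}\label{hyp}
\lim_{|x|\to\infty}|x|^{-2H}\Gamma(x)=1,\qquad \sup_{|x|\le1}|x|^{-2\eta}\Gamma(x)<\infty.
\end{equation}
The \emph{fractional noise} $\cW$ corresponds to $\Gamma(x)=|x|^{2H}$, that is $\varrho(\dd k)=c|k|^{-n-2H}\dd k$.

Expectations over paths are denoted by $\bE$ and those over the environment by $\bbE$. Given $\beta>0$, the polymer measure $\mu_L$ has a density proportional to $e^{\beta W_{0,L}(B)}$ with respect to Wiener measure. Let $Z(s,x;t,y)$ be the mean of $e^{\beta W_{s,t}(B)}$ for a Brownian bridge from $(s,x)$ to $(t,y)$. Set
\[
w_L:=(\beta^2L^3)^{1/(4-2H)}\asymp L^\xi,\qquad \tau_L:=L/w_L^2\asymp L^{-\chi}.
\]
For $u=(s,x;t,y)$ with $0\le s<t$, the rescaled free energy is
\begin{equation}\label{LL}
\cL_L(u):=\tau_L\Big[\log Z(sL,xw_L;tL,yw_L)-(t-s)\bbE\log Z(0,0;L,0)\Big]-\frac{|y-x|^2}{2(t-s)}.
\end{equation}
We shall see that it has a continuous version. The regularized form of \eqref{formal} is
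\begin{equation}\label{SK}
S^K(u):=\sup_\psi\Big\{\cW^K(t,y)-\cW^K(s,x)-\int_s^t\Big(\nabla\cW^K(r,\psi_r)\cdot\dot\psi_r+\tfrac12|\dot\psi_r|^2\Big)\dd r\Big\}.
\end{equation}
Here $\psi$ ranges over the $H^1$ paths from $(s,x)$ to $(t,y)$, and the energy has been integrated by parts, as in \cite{EKMS}.

\subsection{Review of known results}

For bounded traps, W\"uthrich proved that the volume exponent is at most $3/4$, and at least $3/5$ in the plane \cite{W1,W2}. For isotropic first-passage percolation with finite range, the corresponding bound $\chi\le1/2$ was recently made strict \cite{BSS,AB}. For heavy-tailed traps, Lacoin matched his lower bound on one line of the parameter space \cite{L2}. He treated directed polymers with decaying spatial correlations in \cite{L0}. Exponents of the form \eqref{exponents} were predicted for the KPZ equation with correlated noise in \cite{MHKZ}, and the limit $n\to\infty$ is studied in \cite{BK}.

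The closest works concern lattice ground states. Dembin, Elboim and Peled \cite{DEP} determine the exponents for polymers and interfaces in fractional Brownian disorder. Otto, Palmieri and Wagner \cite{OPW} analyze the logarithmically divergent energy and the regularity of the minimizer when $n=1$ and $H=1/2$. These results give the size of the fluctuations. To our knowledge, convergence was not known for any $H\in(0,1)$.

Scaling limits in strong disorder are available in two other situations. In dimension $1+1$, the directed landscape \cite{DOV} was constructed from exact formulas. For very heavy-tailed environments, the largest weights dominate and no renormalization is needed \cite{HM,AL}. Neither mechanism is present here.

\subsection{Main results}

\begin{theorem}[The limit]\label{thm:limit}
Let $n\ge1$, $H\in(0,1)$ and $c_K:=\bbE S^K(0,0;1,0)$. As $K\to\infty$, the field $S^K(u)-c_K(t-s)$ converges in probability, locally uniformly on $\{s<t\}$, to a continuous field $\cL$ with the following properties.
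\begin{enumerate}
\item For all $s<r<t$ and $x,y$, almost surely,
\begin{equation}\label{compo}
\cL(s,x;t,y)=\max_z\big(\cL(s,x;r,z)+\cL(r,z;t,y)\big).
\end{equation}
\item $\cL$ is not Gaussian, and it is independent over disjoint time intervals. For $a>0$, the field $a^{-\chi}\cL(as,a^\xi x;at,a^\xi y)$ has the law of $\cL$, up to a deterministic multiple of $t-s$.
\item There is a continuous path $\Pi$ on $[0,1]$ such that, for each $t\in(0,1)$, almost surely $(\Pi_t,\Pi_1)$ is the unique maximizer of $\cL(0,0;t,z)+\cL(t,z;1,y)$. Its finite-dimensional laws are log-concave, and $\Pi_1$ has a density.
\end{enumerate}
\end{theorem}

\begin{theorem}[Universality]\label{thm:main}
Assume \eqref{hyp} and fix any $\beta>0$. Let $\bar\mu_L$ be the law of $(B_{tL}/w_L)_{t\in[0,1]}$ under $\mu_L$. Then, as $L\to\infty$,
\[
(\cL_L,\bar\mu_L)\Longrightarrow(\cL,\delta_\Pi),
\]
for the topologies of locally uniform convergence and of weak convergence on $C([0,1],\R^n)$.
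\end{theorem}

In particular the volume exponent exists and equals $\xi$.

\begin{rem}
By scaling, $c_K=K^{-\chi/\xi}\,\bbE S^1(0,0;K^{1/\xi},0)$. The function $t\mapsto\bbE S^1(0,0;t,0)$ is positive and superadditive, so $c_K\ge cK^{(1-\chi)/\xi}$, which diverges for $H<1/2$. Thus $\cL$ gives a meaning to the inviscid KPZ equation $\partial_th=\frac12|\nabla h|^2+\dot\cW-\infty$.
\end{rem}

We now return to the model of \cite{L1}, with $d=n+1$. Let $(\omega_i,r_i)$ be a Poisson process on $\R^d\times[1,\infty)$ with intensity $\alpha r^{-\alpha-1}\dd y\dd r$, and let $V(z)=\sum_ir_i^{-\gamma}\mathbf 1_{|z-\omega_i|\le r_i}$. Let $T_L$ be the hitting time of $\{L\}\times\R^n$, and fix $\lambda>0$. The measure $\mu_L^\omega$ has a density proportional to $\exp(-\beta\int_0^{T_L}(\lambda+V(B_t))\dd t)$ with respect to Wiener measure in $\R^d$. We write $B^\perp$ for the last $n$ coordinates.

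\begin{theorem}[Poissonian traps]\label{thm:traps}
Assume that $|\alpha-d|<\gamma$ and $\theta:=\alpha+2\gamma-d<1$, and set $H=(1-\theta)/2$. There are $c_0,\varepsilon_0>0$ such that the following holds for $\beta=L^{-2\chi+2\varepsilon}$ with $0<\varepsilon<\varepsilon_0$. The law under $\mu_L^\omega$ of $\big(B^\perp_{tT_L}/(c_0L^\xi)\big)_{t\in[0,1]}$ converges in distribution to $\delta_\Pi$.
\end{theorem}

The temperature is high here, but disorder is strong: thermal fluctuations are smaller than $L^\xi$ by a power of $L$. An analogue of Theorem \ref{thm:main} for interfaces is stated and proved in Appendix \ref{app:int}.

\subsection{Further questions}

We expect Theorem \ref{thm:traps} to hold for fixed $\beta$, but we have not proved this. Our main inequality uses the Gaussian law and an exact shear invariance, and the trap model has these properties only on large scales.

The range $H>0$ corresponds exactly to $\xi>3/4$. When $\xi\le3/4$, the high frequencies no longer have a small variance after rescaling, and our argument gives no convergence. The regime $\gamma<\alpha-d$ of \cite{L1}, in which single traps matter, is not covered either.

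\section{Proof of Theorems \ref{thm:limit} and \ref{thm:main}}

\subsection{Sketch of proof}

We work with $\phi_t=B_{tL}/w_L$, a Brownian motion of variance $\tau=\tau_L$. Its weight is $e^{X(\phi)/\tau}$, where $X=X_L$ is a noise of the form \eqref{noise}, with a spectral measure $\varrho_L$ and variogram $\Gamma_L(x)=w_L^{-2H}\Gamma(w_Lx)$. For large $L$,
\begin{equation}\label{unif}
\tau\le1,\qquad \Gamma_L(x)\le C(|x|^{2\eta}+|x|^{2H}).
\end{equation}
Moreover $\Gamma_L(x)\to|x|^{2H}$. By the convergence theorem for infinitely divisible laws, the restriction of $\varrho_L$ to $\{|k|>K\}$ converges weakly to that of the fractional noise. Hence the variogram of $X_L^K$ converges to that of $\cW^K$, and
\begin{equation}\label{spec}
\varrho_L(|k|>K)\to cK^{-2H},\qquad \limsup_{L\to\infty}\int_{|k|\le K}|k|^2\varrho_L(\dd k)<\infty.
\end{equation}
For $u=(s,x;t,y)$, let $\ell_u$ be the linear path from $(s,x)$ to $(t,y)$, and let $b$ be a standard bridge on $[s,t]$. Set
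\[
F(u):=\tau\log\bE\exp\big(X_{s,t}(\ell_u+\sqrt\tau\,b)/\tau\big).
\]
For every deterministic path $\ell$,
\begin{equation}\label{shear}
X(\ell+\cdot)-X(\ell)\quad\text{has the same law as }X.
\end{equation}
This is the statistical tilt symmetry of \cite{SVBO}. It shows that $F(u)-X_{s,t}(\ell_u)$ has the law of $F(s,0;t,0)$, so that $\bbE F(u)=:m(t-s)$ does not depend on $x,y$. With this notation,
\[
\cL_L(u)=F(u)-(t-s)m(1)-\frac{|y-x|^2}{2(t-s)}.
\]
A superscript $K$ means that $X$ is replaced by $X^K$.

The main step (Section \ref{sec:seen}) is to show that the variance of $F-F^K$ is at most of order $\varrho_L(|k|>K)$. Conditionally on $X^K$, this is the usual Gaussian concentration. The new point is that the conditional mean of $F-F^K$, which may be very large, hardly depends on $X^K$. The same inequality gives tightness (Section \ref{sec:reg}). For fixed $K$, the limit $\tau\to0$ is a classical large deviation problem (Section \ref{sec:smooth}). We then let $K\to\infty$.

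\subsection{The environment seen from the path}\label{sec:seen}

We call $Y$ \emph{$v$-sub-Gaussian} if $\bbE e^{a(Y-\bbE Y)}\le e^{a^2v/2}$ for all real $a$. We use two classical facts. Marginals of log-concave functions are log-concave \cite{Pr}. A probability density $e^{-|h|^2/2-U(h)}$ with $U$ convex satisfies the Brascamp--Lieb inequality \cite{BL}
\begin{equation}\label{BL}
\var f(h)\le\bbE|\nabla f(h)|^2 .
\end{equation}

We start in finite dimension. Fix $k_1,\dots,k_J\in\R^N$, a positive definite matrix $Q$, and $\tau>0$. Let $g$ be a standard Gaussian vector in $\mathbb C^J\simeq\R^{2J}$. For $c\in\mathbb C^J$, define a \emph{trigonometric field} and its free energy by
\[
X^c_g(x):=\re\sum_jc_jg_je^{ik_j\cdot x},\qquad
\mathcal F(c):=\tau\log\int_{\R^N}e^{(X_g^c(x)-\frac12Qx\cdot x)/\tau}\dd x .
\]
Sample $g$, then sample $x$ from the corresponding Gibbs measure $\langle\cdot\rangle_c$. The environment seen from $x$ is $h:=(g_je^{ik_j\cdot x})_j$. It satisfies $X^{c'}_g(x+y)=X^{c'}_h(y)$ for all $c'$ and $y$.

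\begin{lemma}\label{lem:logc}
The law of $x$ is log-concave. The law of $h$ satisfies \eqref{BL}, and a linear form in $h$ of norm $\sqrt v$ is $v$-sub-Gaussian.
\end{lemma}

\begin{proof}
For fixed $x$ the map $g\mapsto h$ is orthogonal, so $(g,x)\mapsto(h,x)$ preserves Lebesgue measure and $|h|=|g|$. In the partition function, we write the variable of integration as $x+y$. The term $\frac12Qx\cdot x$ then cancels between numerator and denominator, and $(h,x)$ has density
\[
(2\pi)^{-J}e^{-|h|^2/2}\left[\int_{\R^N}\exp\Big(\frac{X^c_h(y)-X^c_h(0)-Qx\cdot y-\frac12Qy\cdot y}{\tau}\Big)\dd y\right]^{-1}.
\]
For each $y$ the exponent is affine in $(h,x)$. By H\"older's inequality, the logarithm of the integral is convex in $(h,x)$. Integrating out $h$ gives the first claim. Integrating out $x$ shows that $h$ has a density $e^{-|h|^2/2-U(h)}$ with $U$ convex. This form is preserved by exponential tilts. So by \eqref{BL}, the log-Laplace transform of the linear form has second derivative at most $v$.
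\end{proof}

For the maximizer of a Brownian motion minus a parabola, log-concavity was proved in \cite{BW} from an exact formula.

\begin{proposition}\label{prop:contr}
For all $c,c'$, the variable $\mathcal F(c')-\mathcal F(c)$ is $|c'-c|^2$-sub-Gaussian.
\end{proposition}

\begin{proof}
Put $c_\vartheta=c+\vartheta(c'-c)$ and $O=X_g^{c'-c}(x)$. Then $\mathcal F(c')-\mathcal F(c)=\int_0^1\langle O\rangle_{c_\vartheta}\dd\vartheta$. Now $O=X_h^{c'-c}(0)$ is a linear form in $h$ of norm $|c'-c|$. By Jensen's inequality and Lemma \ref{lem:logc}, the centered Laplace transform of $\mathcal F(c')-\mathcal F(c)$ at $a$ is at most
\[
\int_0^1\bbE\big\langle e^{a(O-\bbE\langle O\rangle_{c_\vartheta})}\big\rangle_{c_\vartheta}\dd\vartheta\le e^{a^2|c'-c|^2/2}.\qedhere
\]
\end{proof}

The bound involves neither $N$, $Q$, $\tau$ nor the size of $c$. It therefore passes to the polymer.

\begin{proposition}\label{prop:key}
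Let $u=(s,x;t,y)$ and $u'=(s,x';t,y')$.
\begin{enumerate}
\item $F(u)-F(u')$ is centered and $v$-sub-Gaussian, with $v=\int_s^t\Gamma_L(\ell_u-\ell_{u'})$.
\item $\var\big(F(u)-F^K(u)\big)\le4(t-s)\varrho_L(|k|>K)$.
\item The finite-dimensional laws of $\phi$ under $\bbE\bar\mu_L$ are log-concave.
\end{enumerate}
\end{proposition}

\begin{proof}
Restrict the intensity $\dd r\,\varrho_L(\dd k)$ to $(s,t)\times\{1/j\le|k|\le j\}$. Take its image under a map of this set into itself which has finite range, moves points by at most $j^{-2}$, and preserves both $\{|k|\le K\}$ and $\{|k|>K\}$. The resulting energy depends on finitely many values of the path, which form a Gaussian vector.

If the term $-1$ is dropped from \eqref{noise}, the energies of $\ell_u+\cdot$ and of $\ell_{u'}+\cdot$, and their truncations, are trigonometric fields built on the same $g$. So Proposition \ref{prop:contr} and Lemma \ref{lem:logc} apply. The dropped terms do not depend on the path. They cancel in (1) and play no role in (3). In (2) they add a variable of variance at most $(t-s)\varrho_L(|k|>K)$, which accounts for the factor $4$.

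As $j\to\infty$ the covariances converge, by dominated convergence. The variances are bounded by $C\int(1\wedge|k|^2\|\phi\|_\infty^2)\varrho_L(\dd k)$, which is $o(\|\phi\|_\infty^2)$. Lemma \ref{lem:sample} gives the joint convergence in law of free energies and Gibbs averages. The sub-Gaussian bounds pass to the limit, and so does log-concavity \cite{Bo}.
\end{proof}

\subsection{Regularity of the free energy}\label{sec:reg}

In this section times lie in a fixed bounded interval. Constants depend only on that interval, on $n$, on \eqref{unif}, and on the order $p\ge2$ of the moments. Everything applies to $X^K$ as well, uniformly in $K$.

Fix $s<t$ and $z_0\in\R^{2n}$, and view $F$ as a function of the endpoints $z=(x,y)$. By Proposition \ref{prop:key}(1) and Lemma \ref{lem:chain},
\begin{equation}\label{M}
|F(z)-F(z_0)|\le M\big(|z-z_0|^{\eta/2}+|z-z_0|\big)\quad\text{for all }z,\qquad\text{with }\|M\|_p\le C.
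\end{equation}

\begin{proposition}\label{prop:tight}
Let $\kappa=\eta/4$. On each compact subset of $\{s<t\}$,
\[
\|\cL_L(u)\|_p\le C,\qquad\|\cL_L(u)-\cL_L(u')\|_p\le C|u-u'|^\kappa .
\]
Moreover $\bbE\bar\mu_L(|\phi_t-\phi_s|^p)\le C|t-s|^{p/2}$. Hence $\cL_L$ has a continuous version, and $(\cL_L,\bar\mu_L)$ is tight.
\end{proposition}

\begin{proof}
\emph{Paths.} By the Markov property, the law of $(\phi_s,\phi_t,\phi_1)$ under $\bar\mu_L$ is the Gaussian law tilted by $e^{G/\tau}$, where $G$ is the sum of the three free energies between the successive points. Divide each increment by the square root of its duration. By \eqref{M}, Lemma \ref{lem:tilt} applies to $G-G(0)$ in these variables, and gives the bound on $\phi_t-\phi_s$.

\emph{One point.} The same argument bounds the moments of $\phi_r$ for the polymer from $(s,0)$ to $(t,0)$. The Malliavin derivative of $F(s,0;t,0)$ has squared norm at most $\langle\int_s^t\Gamma_L(\phi_r)\dd r\rangle$. The Gaussian Poincar\'e inequality in $L^p$ and \eqref{shear} then give, for bounded $x,y$,
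\begin{equation}\label{onept}
\|F(u)-m(t-s)\|_p\le C\sqrt{t-s}.
\end{equation}

\emph{Time increments.} Let $s<r<t$, $\delta=(r-s)\wedge(t-r)$, $z_0=\ell_u(r)$, and $G(z)=F(s,x;r,z)+F(r,z;t,y)$. Then
\begin{equation}\label{markov}
F(u)=\tau\log\bE\,e^{G(z_0+\sqrt{\delta'}\,U)/\tau},\qquad\delta'=\frac{(r-s)(t-r)}{t-s}\le\delta,
\end{equation}
where $U$ is centered Gaussian with covariance $\tau I$. By \eqref{M}, $|G(z_0+\sqrt{\delta'}U)-G(z_0)|\le CM\delta^\kappa(1+|U|)$. So Lemma \ref{lem:tilt} gives
\begin{equation}\label{split}
\|F(u)-G(z_0)\|_p\le C\delta^\kappa.
\end{equation}
Apply \eqref{onept} to the short piece and \eqref{M} to the long one. This proves the H\"older bound for the centered field $F(u)-m(t-s)$.

\emph{The mean.} Put $\tilde m(t)=m(t)-tm(1)$. Taking expectations in \eqref{split},
\begin{equation}\label{add}
|\tilde m(t+t')-\tilde m(t)-\tilde m(t')|\le C(t\wedge t')^\kappa,\qquad\tilde m(1)=0.
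\end{equation}
The quantity $S=\sup_{(0,1]}|\tilde m|$ is finite by Jensen's inequality. By \eqref{add}, $|\tilde m|\le S+C$ on $(0,2]$, and $|\tilde m(t)|\le\frac12|\tilde m(2t)|+Ct^\kappa$. Hence $S\le C$. Iterating the last inequality gives $|\tilde m(t)|\le Ct^\kappa$, and \eqref{add} shows that $\tilde m$ is uniformly H\"older. Kolmogorov's criterion completes the proof.
\end{proof}

Below we pass to subsequences and use Skorokhod's representation. We always include among the converging variables the countably many variables $M$ from \eqref{M} that are needed. Laplace's method (Lemma \ref{lem:tilt}) then applies almost surely. In particular, \eqref{markov} shows that every limit of $\cL_L$ or of $\cL_L^K$ satisfies \eqref{compo}.

\subsection{The limit for a smooth noise}\label{sec:smooth}

On a bounded time interval, put
\[
\|X\|_*:=\sup_{t,x}\frac{|\nabla X(t,x)|+|\nabla^2X(t,x)|}{(1+|x|)^{1/2}}.
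\]
The spatial derivatives of $X_L^K$ are stationary in $x$ and Brownian in $t$. Their variances are bounded in $L$, by \eqref{spec}. Kolmogorov's criterion and a union bound over unit cubes show that $X_L^K$ is tight for $\|\cdot\|_*$. Since the covariances converge, $(X_L^K)_{K\ge1}\Rightarrow(\cW^K)_{K\ge1}$ in this topology.

\begin{lemma}\label{lem:smooth}
For each $K$, $(\cL_L^K,X_L^K)\Rightarrow(S^K-c_K(t-s),\cW^K)$.
\end{lemma}

\begin{proof}
Along a subsequence, assume that the pair converges almost surely to $(\cL^K,\cW^K)$. Write $X=X_L^K$. Let $\phi$ start from $(s,x)$ with a free end. Summation by parts in the Riemann sums gives
\[
X_{s,t}(\phi)=X(t,\phi_t)-X(s,x)-\int_s^t\nabla X(r,\phi_r)\cdot\dd\phi_r-\frac\tau2\int_s^t\Delta X(r,\phi_r)\dd r.
\]
Let $f$ be Lipschitz. By the Gibbs variational principle,
\[
A_L:=\tau\log\bE\,e^{(X_{s,t}(\phi)+f(\phi_t))/\tau}=\sup_{\mathbf Q}\big\{\bE_{\mathbf Q}[X_{s,t}(\phi)+f(\phi_t)]-\tau\,\mathrm{Ent}(\mathbf Q|\bP)\big\}.
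\]
If $\mathbf Q$ has finite relative entropy, then $\phi=\psi+\sqrt\tau B$, where $B$ is a $\mathbf Q$-Brownian motion and $\tau\,\mathrm{Ent}(\mathbf Q|\bP)=\frac12\bE_{\mathbf Q}\|\dot\psi\|_2^2$ \cite{Fo}. Every deterministic $\psi\in H^1$ starting from $x$ arises in this way.

The integral against $\dd B$ has mean zero. Let $\mathcal A(\psi)$ be the functional maximized in \eqref{SK}, with $y=\psi_t$. Replacing $\phi$ by $\psi$ and $X$ by $\cW^K$, we see that the quantity in braces equals
\[
\bE_{\mathbf Q}[\mathcal A(\psi)+f(\psi_t)]+O\big(\sqrt\tau+\|X-\cW^K\|_*\big)\big(1+\bE_{\mathbf Q}\|\dot\psi\|_2^2\big).
\]
Since $\mathcal A(\psi)+f(\psi_t)\le C-\frac14\|\dot\psi\|_2^2$, it follows that $A_L\to\sup_y(S^K(s,x;t,y)+f(y))$.

On the other hand, Laplace's method gives $A_L-(t-s)m^K(1)\to\max_y(\cL^K(s,x;t,y)+f(y))$. So $m^K(1)$ converges to a constant $c$. Take $f=-j|\cdot-y|$ and let $j\to\infty$. As $S^K$ and $\cL^K$ are continuous, $\cL^K=S^K-c(t-s)$. Finally $\bbE\cL^K(0,0;1,0)=0$ by uniform integrability, so $c=c_K$.
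\end{proof}

\subsection{End of the proof}

\emph{Free energy.} Consider any subsequential limit $(\cL,(\cW^K)_K)$ of $(\cL_L,(X_L^K)_K)$. By Proposition \ref{prop:key}(2), \eqref{spec} and Lemma \ref{lem:smooth},
\begin{equation}\label{rate}
\var\big(\cL(u)-S^K(u)\big)\le C(t-s)K^{-2H}.
\end{equation}
Thus $\cL(u)-\bbE\cL(u)$ is the $L^2$ limit of $S^K(u)-\bbE S^K(u)$. It is a function of $\cW$ which does not depend on the subsequence, on $\beta$ or on $\Gamma$.

The mean of $\cL$ has the form $\tilde m(t-s)-|y-x|^2/2(t-s)$, where $\tilde m$ is continuous and $\tilde m(1)=0$. Identity \eqref{compo} expresses $\tilde m(t+t')-\tilde m(t)-\tilde m(t')$ in terms of the centered field. Two candidates for $\tilde m$ therefore differ by a continuous additive function vanishing at $1$, so they are equal. This proves that $\cL_L\Rightarrow\cL$.

By Lemma \ref{lem:smooth}, the fields $S^K-c_K(t-s)$ inherit \eqref{M} and the bounds of Proposition \ref{prop:tight}, uniformly in $K$. They are therefore tight, and their limit points satisfy \eqref{compo}. The argument just given shows that each limit point, taken jointly with $\cL$, equals $\cL$. This is the convergence in probability in Theorem \ref{thm:limit}.

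\emph{Trajectory.} Fix $t\in(0,1)$. By \eqref{shear} with piecewise linear $\ell$, the function $\cL(0,0;t,z)+\cL(t,z;1,y)$ is a field with stationary centered increments minus a positive definite quadratic form. By \eqref{M} and Lemma \ref{lem:argmax}, its maximizer $(\Pi_t,\Pi_1)$ is unique. By Laplace's method, the law of $(\phi_t,\phi_1)$ under $\bar\mu_L$ concentrates at that point. The same argument identifies $\Pi_1$ with the unique maximizer of $\cL(0,0;1,\cdot)$.

Apply this to a countable dense set of times. Since $\bar\mu_L$ is tight, each of its limits is the Dirac mass at a continuous path $\Pi$, which is determined by $\cL$. This proves Theorem \ref{thm:main}. Log-concavity follows from Proposition \ref{prop:key}(3).

\emph{Remaining properties.} Independence and rotation invariance are inherited from $S^K$. The scaling property follows by comparing $\cL_{aL}$ with $\cL_L$.

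Put $Y(y)=\cL(0,0;1,y)+|y|^2/2$. By \eqref{shear} and \eqref{onept}, the standard deviation of $Y(y)$ is at least $c|y|^H-C$. For large $y$, the variable $\cL(0,0;2,0)-\cL(0,0;1,y)-\cL(1,y;2,0)$ is therefore not constant, its last two terms being independent. It is nonnegative by \eqref{compo}, so $\cL$ is not Gaussian.

A rotation invariant log-concave law either has a density or is $\delta_0$ \cite{Bo}. Suppose that $\Pi_1=0$ almost surely. Then $Y(y)-Y(0)\le|y|^2/2$ for all $y$. By stationarity of the increments and continuity, $|Y(y)-Y(y')|\le|y-y'|^2/2$ for all $y,y'$. So $Y$ is constant, which contradicts the growth of its variance. \qed

\section{Proof of Theorem \ref{thm:traps}}

We compare the trap model with the directed polymer in fractional noise at temperature $\tau\asymp L^{-\varepsilon}$. The hypotheses say that $\gamma<\theta<3\gamma$ and $\theta<1$. We choose a small $\delta>0$ first, and then $\varepsilon_0$ much smaller than $\delta$. Constants in exponents of $L$ do not depend on $\delta$ or $\varepsilon$.

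\subsection{Rescaling}

Set
\[
\bar\lambda=\lambda+\bbE V(0),\qquad v=\sqrt{2\beta\bar\lambda},\qquad\sigma=c_0L^{\xi-1},\qquad\tau=(vL\sigma^2)^{-1}\asymp L^{-\varepsilon}.
\]
By Girsanov's theorem, the factor $e^{-\beta\bar\lambda T_L}$ amounts to a drift $ve_1$. Divide lengths by $L$ and times by $L/v$. The path becomes $z_t=te_1+\sigma\phi_t$, where $\phi$ is a Brownian motion of variance $\tau$ in $\R^d$. Let $T$ be the time at which its first coordinate reaches $1$, and let $\nu_\phi$ be its occupation measure up to $T$.

The traps become balls $A=B(y,r)$ with intensity $\mathsf n=\alpha L^{d-\alpha}r^{-\alpha-1}\mathbf 1_{r\ge1/L}\dd r\dd y$. Put $q(r)=(Lr)^{-\gamma}/(2\bar\lambda\sigma^2)$. For a function $\nu$ of balls, let $I(\nu)$ be the sum over the traps of $q(r)\nu(A)$, minus its mean. The Gibbs weight is then proportional to $e^{X(\phi)/\tau}$, with $X(\phi)=-I(\nu_\phi-\nu_0)$, and
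\begin{equation}\label{norm}
\|\nu\|^2:=\var I(\nu)=\frac{\alpha\,\sigma^{\theta-1}}{4\bar\lambda^2c_0^{3+\theta}}\int_{1/L}^\infty\!\int\nu(B(y,r))^2\dd y\,\frac{\dd r}{r^{\theta+d+1}}.
\end{equation}
We compare $X$ with $Y(\phi)=\cW_{0,1}(\phi^\perp)$.

Call a measure \emph{$N$-thin} ($N\ge1$) if its projection on the first axis has density at most $N$. Such a measure gives mass at most $2Nr$ to a ball of radius $r$. For $N$-thin measures of bounded mass, we bound one factor in \eqref{norm} by its supremum and obtain the following.
\begin{itemize}
\item[(a)] The radii $r\le\Delta$ contribute at most $CN(\Delta/\sigma)^{2H}$ to $\|\nu\|^2$.
\item[(b)] If $\nu,\nu'$ are occupation measures, on the same time interval, of paths at uniform distance at most $\Delta$, then $\|\nu-\nu'\|^2\le CN(\Delta/\sigma)^{2H}$. Indeed $\int|\nu(A)-\nu'(A)|\dd y\le Cr^{d-1}(r\wedge\Delta)$.
\item[(c)] If $\nu$ has mass at most $\Delta$, then $\|\nu\|^2\le CN\sigma^{\theta-1}\Delta^{2-\theta}$.
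\end{itemize}
Next suppose that $\sigma|\phi_t|\le\Delta\le C$ for $t\le T\vee1$, so that $|T-1|\le\Delta$. For $r\ge\Delta$,
\[
|\nu_\phi(A)-\nu_0(A)|\le\bar\nu_\Delta(A):=\nu_0\big\{z:\big||z-y|-r\big|\le\Delta\big\}+\Delta\mathbf 1_{|y-e_1|\le3r}.
\]
The first term is at most $4\sqrt{r\Delta}$, and its integral in $y$ is at most $Cr^{d-1}\Delta$. Hence
\begin{equation}\label{barnu}
\int\bar\nu_\Delta(A)^2\dd y\le Cr^d\Delta,\qquad\int\bar\nu_\Delta(A)^3\dd y\le Cr^d\Delta^2.
\end{equation}

\subsection{Discarding irregular trajectories}

Cut $z$ into $\lceil vL\rceil$ independent pieces, at the hitting times of equally spaced hyperplanes. Multiply lengths and times by $vL$. Each piece becomes a standard Brownian motion with unit drift, stopped after advancing by a distance in $[1/2,1]$. Its law has density at most $e$ with respect to Wiener measure, and its duration $t_i$ satisfies $\bE e^{t_i/2}\le e$.

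The \emph{size} of a piece is the largest of three numbers: its duration, the range of its first coordinate, and the maximal local time of that coordinate. On a time interval of length $a$, the last two have Gaussian tails on the scale $\sqrt a$. So the size exceeds $a$ with probability at most $Ce^{-ca}$. The pieces of size at most $N$ contribute a $CN^2$-thin measure to $\nu_\phi$.

Let $\cG$ be the set of paths for which all sizes, and the $\frac13$-H\"older constant of $\phi$ on $[0,2]$, are at most $L^\delta$. Then $\bP(\cG^c)\le Ce^{-cL^\delta}$.

\begin{lemma}\label{lem:good}
For both $X$ and $Y$, the Gibbs probability of $\cG^c$ tends to zero in probability.
\end{lemma}

\begin{proof}
For $Y$, Jensen's inequality shows that the partition function exceeds $e^{-\tau^{-2}}$ with high probability. Moreover $\bbE\bE e^{2Y/\tau}\le e^{\tau^{-C}}$, and the claim follows from the Cauchy--Schwarz inequality.

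For $X$, let $\cS_j$ be the set of paths for which $j\ge0$ is the least integer with $\sup_{t\le T\vee1}|\phi_t|\le2^j$, and put $\Delta_j=2^j\sigma$. On $\cS_j$ one has $T\le1+\Delta_j$, so for $j\ge1$
\[
\bP(\cS_j)\le C\exp\Big(-\frac{c\,4^j}{\tau(1+\Delta_j)}\Big).
\]
Write $\nu_\phi=\nu'+\nu''$, where $\nu''$ comes from the pieces of size larger than $\log^2L$. The event $\cS_0\cap\{\nu''=0\}$ has probability at least $1/2$. On it $\var X(\phi)\le C\log^4L$, by (a) and \eqref{barnu}. Jensen's inequality again bounds the partition function below by $e^{-\tau^{-2}}$, with high probability.

Let $\rho=\bbE V(0)/2\bar\lambda<1/2$. Since the traps are repulsive, $-I(\nu)/\tau\le\rho\,vL\,|\nu|$ for any measure $\nu$ of mass $|\nu|$. This remains true if only some radii are kept. We have $\bE e^{vLT/2}=e^{vL}$, and $\|\nu_0\|/\tau=o(vL)$. By H\"older's inequality, if $C_0$ is large, the sets $\cS_j$ with $\Delta_j>C_0$ have total weight at most $e^{-vL}$, with high probability.

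For the other $j$, define
\[
g_\phi=\nu'\mathbf 1_{r\le\Delta_j}+(\nu_\phi-\nu_0+\bar\nu_{\Delta_j})\mathbf 1_{r>\Delta_j},\qquad
g_j=\nu_0\mathbf 1_{r\le\Delta_j}+\bar\nu_{\Delta_j}\mathbf 1_{r>\Delta_j}.
\]
On $\cS_j$ we have $g_\phi\ge0$ and
\[
X(\phi)/\tau\le-I(g_\phi)/\tau+I(g_j)/\tau+\rho\,vL|\nu''|.
\]
We treat the three terms in turn.
\begin{itemize}
\item By (a) and \eqref{barnu}, $\|g_\phi\|^2\le C2^{2Hj}\log^4L$. As $g_\phi\ge0$, we have $\bbE e^{-I(g_\phi)/\tau}\le e^{\|g_\phi\|^2/2\tau^2}$.
\item Similarly $\|g_j\|^2\le C2^{2Hj}$. By Chebyshev's inequality, with high probability $I(g_j)\le2^{2Hj}/\tau$ for all $j$.
\item If $p>1$ and $p\rho<1/2$, then $\bE e^{p\rho vL|\nu''|}\le(1+Ce^{-c\log^2L})^{\lceil vL\rceil}\le C$.
\end{itemize}
On the event in the second item, H\"older's inequality bounds the expected weight of the remaining part of $\cG^c$ by
\[
C\sum_j\exp\big(C\tau^{-2}2^{2Hj}\log^4L-c2^j-cL^\delta\big).
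\]
Since $2H<1$ and $\varepsilon_0$ is much smaller than $\delta$, this is at most $e^{-cL^\delta/2}$.
\end{proof}

\subsection{Comparison with the Gaussian model}

\begin{lemma}\label{lem:cov}
For a suitable $c_0$, uniformly in $\phi,\phi'\in\cG\cup\{0\}$,
\[
\|\nu_\phi-\nu_{\phi'}\|^2=\int_0^1|\phi_t^\perp-\phi_t'^\perp|^{2H}\dd t+O(L^{C\delta-c}).
\]
\end{lemma}

\begin{proof}
Let $J=\lceil\sigma^{-1/4}\rceil$. We make three changes, each of which costs $O(L^{C\delta-c})$. First, by (b), we replace $\phi$ by a step function of mesh $1/J$. Second, we delete its first coordinate and replace $T$ by $1$. This moves a mass at most $CJ\sigma L^\delta$, so (c) applies. Third, by (a), we extend \eqref{norm} to all $r>0$. By scaling, \eqref{norm} then becomes
\[
c_1c_0^{-3-\theta}\sigma^{\theta-1}\iint|z-z'|^{-\theta}\nu(\dd z)\nu(\dd z').
\]
Let $\psi,\psi'$ be the two transversal step functions, and put $k(a,x)=|a|^{-\theta}-(a^2+\sigma^2|x|^2)^{-\theta/2}$. The double integral equals
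\[
\int_0^1\!\!\int_0^1\big(2k(t-s,\psi_t-\psi'_s)-k(t-s,\psi_t-\psi_s)-k(t-s,\psi'_t-\psi'_s)\big)\dd s\dd t.
\]
The function $k$ increases with $|x|$, and $\int k\dd a=c_2|\sigma x|^{1-\theta}$ and $\int|a|k\dd a=c_3|\sigma x|^{2-\theta}$. Replace $\psi_s,\psi'_s$ by $\psi_t,\psi'_t$, and let $s$ range over $\R$. Only pairs $(s,t)$ in different mesh intervals are affected, so the error is at most $CJ(\sigma L^\delta)^{2-\theta}$. What remains is $2c_2\sigma^{1-\theta}\int|\psi-\psi'|^{2H}$. We choose $c_0^{3+\theta}=2c_1c_2$.
\end{proof}

We conclude by an interpolation of Lindeberg type, in the spirit of \cite{Ch}. Let $f$ be a bounded function of finitely many paths. Let $\Phi(X)$ be its average over independent samples from the Gibbs measure of $X$ conditioned on $\cG$. The $j$-th derivative of $\Phi$ in a direction $h$ is a finite combination of terms $\tau^{-j}\langle f\,h(\phi^{i_1})\cdots h(\phi^{i_j})\rangle$. It is therefore bounded by $C\tau^{-j}\langle|h|^j\rangle$.

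Let $X_a$ be the sum of $\sqrt{1-a}\,Y$ and of an independent version of $X$ built with intensity $a\mathsf n$. Put $h_A(\phi)=-q(r)(\nu_\phi-\nu_0)(A)$. The Poisson part contributes
\[
\bbE\int\big(\Phi(X_a+h_A)-\Phi(X_a)-\Phi'(X_a)h_A\big)\,\mathsf n(\dd A)
\]
to the derivative of $\bbE\Phi(X_a)$ in $a$. Expand this to second order. By Lemma \ref{lem:cov} and Gaussian integration by parts, the second-order term cancels the Gaussian contribution, up to $O(\tau^{-2}L^{C\delta-c})$.

For the remainder, set $\Delta=2\sigma L^\delta$, and note that
\[
\sigma q(\sigma)\asymp L^{-(3\gamma-\theta)/(3+\theta)}.
\]
If $r>\Delta$, then $|h_A|\le q(r)\bar\nu_\Delta(A)$ on $\cG$. By \eqref{barnu}, the cube of this bound has $\mathsf n$-integral at most $CL^{C\delta}\sigma q(\sigma)$.

If $r\le\Delta$, then $|h_A|\le CL^{C\delta}\sigma q(\sigma)\le\tau$ on $\cG$, by thinness and because $\gamma<1$. Adding a fraction of $h_A$ thus changes Gibbs averages by a bounded factor. Since $\int h_A(\phi)^2\,\mathsf n(\dd A)\le CL^{C\delta}$, we get a bound of the same form.

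Altogether $|\bbE\Phi(X)-\bbE\Phi(Y)|\le C\tau^{-3}L^{C\delta-c}\to0$. By Lemma \ref{lem:good}, the conditioning on $\cG$ can be removed. So the random law of $(\phi_t^\perp)_{t\le1}$ has the same limiting moments for $X$ and for $Y$. For $Y$ it converges to $\delta_\Pi$, by Theorem \ref{thm:main}. Finally, $\sup_{t\le1}|\phi_{tT}-\phi_t|\to0$ uniformly on $\cG$. \qed

\appendix

\section{Estimates}

\begin{lemma}\label{lem:sample}
For $j\le\infty$, let $X_j^1,\dots,X_j^q$ be centered jointly Gaussian fields indexed by a probability space, on which expectation is written $\bE$. Assume that the covariances converge pointwise as $j\to\infty$, and that $\sup_{i,j}\bE\,e^{2\var X_j^i}<\infty$. Then for bounded $f_i$, the vector $(\bE f_ie^{X_j^i})_{i\le q}$ converges in law to $(\bE f_ie^{X_\infty^i})_{i\le q}$.
\end{lemma}

\begin{proof}
Replace $\bE$ by the average over $N$ independent samples. The error is $O(N^{-1/2})$ in $L^2$, uniformly in $j$. Given the samples, the average is a continuous function of a Gaussian vector which converges in law.
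\end{proof}

\begin{lemma}\label{lem:chain}
Let $Y$ be a field on $\R^N$ such that $Y(z)-Y(z')$ is centered and $C(|z-z'|^{2\eta}+|z-z'|^{2H})$-sub-Gaussian. Then $Y$ has a continuous version, and for each $z_0$,
\[
\Big\|\sup_{z\ne z_0}\frac{|Y(z)-Y(z_0)|}{|z-z_0|^{\eta/2}+|z-z_0|}\Big\|_p\le C_p\sqrt N.
\]
\end{lemma}

\begin{proof}
Dudley's entropy bound gives continuity and $\|\sup_{|z-z_0|\le r}|Y(z)-Y(z_0)|\|_p\le C_p\sqrt N(r^\eta+r^H)$. Sum over $r=2^j$, $j\in\mathbb Z$.
\end{proof}

\begin{lemma}\label{lem:tilt}
Let $U$ be centered Gaussian in $\R^N$ with covariance $\tau I$, $\tau\le1$, and let $|G(z)|\le M(1+|z|)$. With $C=C(N)$, one has $|\tau\log\bE e^{G(U)/\tau}|\le C(M+M^2)$. Under the law tilted by $e^{G/\tau}$, the probability that $|U|>r$ is at most
\[
\exp\big(-\tau^{-1}(r^2/8-C(1+M)^2)\big).
\]
Suppose moreover that $\tau\to0$, that $M$ stays bounded, and that $G$ converges locally uniformly to a continuous $G_\infty$. Then $\tau\log\bE e^{G(U)/\tau}\to\max_z(G_\infty(z)-|z|^2/2)$, and the tilted laws concentrate on the maximizers.
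\end{lemma}

\begin{proof}
The lower bound on the integral is Jensen's inequality. The upper bound is Gaussian concentration for $|U|$. For the tail, use $G(z)\le|z|^2/8+M+2M^2$ and $\bE e^{|U|^2/4\tau}=2^{N/2}$. The tail bound reduces the last assertion to Laplace's method on a compact set.
\end{proof}

The next argument is close to one of Pimentel \cite{Pi}.

\begin{lemma}\label{lem:argmax}
Let $Y$ be continuous on $\R^N$, with stationary centered increments and $\sup_z|Y(z)-Y(0)|/(1+|z|)\in L^2$. Let $Q$ be positive definite and $G(a)=\max_z(Y(z+a)-\frac12Qz\cdot z)$. The maximizer $z^*$ in $G(0)$ is almost surely unique, and
\[
\bbE|G(a)-G(0)-Qa\cdot z^*|\le Qa\cdot a.
\]
\end{lemma}

\begin{proof}
The law of $G(a)-Y(a)$ does not depend on $a$, so $\bbE[G(a)-G(0)]=0$. Every maximizer satisfies
\[
G(a)-G(0)+\tfrac12Qa\cdot a-Qa\cdot z^*\ge0.
\]
Use this for $a$ and $-a$, take expectations, and let $a\to0$. This shows that $z^*$ is unique and centered. The displayed nonnegative variable therefore has mean $\frac12Qa\cdot a$.
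\end{proof}

\section{Interfaces}\label{app:int}

\subsection{Result}

Let $D\in\{1,2,3\}$. For $v\in\Lambda_L=\{1,\dots,L-1\}^D$, let $U_v$ be independent centered Gaussian fields on $\R^n$, with $U_v(0)=0$ and $\bbE(U_v(x)-U_v(y))^2=\Gamma(x-y)$. Let $\varphi_L$ minimize
\[
\frac12\sum_{v\sim v'}|\varphi_v-\varphi_{v'}|^2-\sum_{v\in\Lambda_L}U_v(\varphi_v)
\]
over the maps $\varphi:\mathbb Z^D\to\R^n$ which vanish outside $\Lambda_L$. Set $\xi_D=(4-D)/(4-2H)$. For $\Gamma(x)=|x|^{2H}$, this model and this exponent are those of \cite{DEP}. The case $n=1$, $H=1/2$ is the usual model for an interface in a random field \cite{GM}.

\begin{theorem}\label{thm:int}
Under \eqref{hyp}, $L^{-\xi_D}\varphi_L(\lfloor L\,\cdot\rfloor)$ converges in law in $L^2([0,1]^D,\R^n)$. The limit depends only on $D$, $n$ and $H$. Its law is log-concave, and it is almost surely nonzero.
\end{theorem}

\subsection{Proof}

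Expand the rescaled surface in the orthonormal basis $2^{D/2}\prod_i\sin(\pi p_iv_i/L)$, $p\in\Lambda_L$, with coefficients $x_p\in\R^n$. The ground state $x^*$ maximizes $X(x)-\frac12Qx\cdot x$. The matrix $Q$ is diagonal, with entries $\lambda_p\ge4|p|^2$ which converge to $\pi^2|p|^2$. The variance of $X(x)-X(x')$ is the spatial average of $\Gamma_L=L^{-2H\xi_D}\Gamma(L^{\xi_D}\cdot)$ applied to the difference of the two surfaces. By Jensen's inequality it is at most $C(|x-x'|^{2\eta}+|x-x'|^{2H})$. The limits \eqref{spec} still hold.

The proof of Proposition \ref{prop:key} applies at positive temperature, with only $k$ to discretize. Its conclusions pass to maxima and maximizers as $\tau\to0$ with $L$ fixed. In particular $x^*$, which is unique by Lemma \ref{lem:argmax}, has a log-concave law.

\emph{Tightness.} Let $z$ denote the coordinates with $2^j\le|p|<2^{j+1}$. Maximizing over the other coordinates leaves $Y(z)-\frac12Qz\cdot z$. By the analogue of Proposition \ref{prop:key}(1), $Y$ satisfies Lemma \ref{lem:chain} with $N\le C2^{jD}$. Comparing $z^*$ with $0$ gives $4^j|z^*|^2\le M(1+|z^*|)$, with $\|M\|_2\le C2^{jD/2}$. Thus
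\[
\bbE|z^*|^2\le C2^{-j(4-D)/2}.
\]
So $x^*$ is tight in $\ell^2$ and $\bbE|x^*|^2\le C$.

\emph{Freezing the high modes.} For a finitely supported $a$, put $G(a)=\max_x(X(x+a)-\frac12Qx\cdot x)$. Define $G^K$ in the same way with $X^K$. Define $G^{K,R}$ by imposing in addition that $x_p=0$ for $|p|>R$. We already know that $\var(G(a)-G^K(a))\le4\varrho_L(|k|>K)$. We claim that
\begin{equation}\label{freeze}
\var\big(G^K(a)-G^{K,R}(a)\big)\le C_K\sum_{|p|>R}\lambda_p^{-2}\le C_KR^{D-4}.
\end{equation}
Replace $X^K(\cdot+a)$ by a trigonometric approximation $X$. By \eqref{spec}, the covariance matrix of $\nabla X(0)$ is at most $b_KI$, for a constant $b_K$. Let $f(\vartheta)=\tau\log\bE e^{X(x)/\tau}$, where $x_p$ is Gaussian with variance $\tau/\lambda_p$ for $|p|\le R$, and $\vartheta\tau/\lambda_p$ for $|p|>R$. The heat equation gives
\[
f'(\vartheta)=\frac12\sum_{|p|>R}\lambda_p^{-1}\big\langle|\nabla_pX(x)|^2+\tau\Delta_pX(x)\big\rangle.
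\]
Both $\nabla X(x)$ and $\Delta_pX(x)$ are linear in the environment $h$ seen from $x$. The first has mean zero, by the symmetry $x\mapsto-x$. Applying \eqref{BL} twice,
\[
\var\Big(\frac12\sum_{|p|>R}\lambda_p^{-1}|\nabla_pX(x)|^2\Big)\le b_K\sum_{|p|>R}\lambda_p^{-2}\,\bbE|\nabla_pX(x)|^2\le nb_K^2\sum_{|p|>R}\lambda_p^{-2}.
\]
By \eqref{BL} again, the Laplacian terms have standard deviation at most $C_{K,L}\tau$. Integrate over $\vartheta\in(0,1]$, remove the approximation by Lemma \ref{lem:sample}, and let $\tau\to0$. This proves \eqref{freeze}.

\emph{Convergence.} Let $x^{K,R}$ be the maximizer in $G^{K,R}(0)$, and let $a$ be supported on $|p|\le R$. Both $G(a)-G(0)$ and $G^{K,R}(a)-G^{K,R}(0)$ are centered. For large $L$, their $L^2$ distance is therefore at most $\epsilon=CK^{-H}+C_KR^{(D-4)/2}$. Apply Lemma \ref{lem:argmax} to both, with $a$ equal to $\sqrt\epsilon$ times a coordinate vector. We get
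\[
\bbE|x^*_p-x_p^{K,R}|\le C\sqrt\epsilon\qquad(|p|\le R).
\]
For fixed $K$ and $R$, the restriction of $X^K$ to these modes converges in law, locally uniformly. Indeed its covariances are convergent Riemann sums, with limits depending only on $D,n,H,K,R$. By Lemmas \ref{lem:chain} and \ref{lem:argmax}, $x^{K,R}$ converges in law as well. Choosing $K$ and then $R$ large makes $\epsilon$ arbitrarily small. So any finite family of coordinates of $x^*$ converges in law. With tightness, this proves the convergence.

\emph{Non-degeneracy.} The Gaussian Poincar\'e inequality gives $\var G(0)\le C(1+\bbE|x^*|^2)\le C$. Moreover $G(a)-X(a)$ has the law of $G(0)$. If $a$ is a large fixed multiple of a coordinate vector, it follows that $\bbE|G(a)-G(0)|\ge1$ for large $L$. Divide the segment $[0,a]$ into small steps, and use Lemma \ref{lem:argmax} on each of them. This gives $\bbE|G(a)-G(0)|\le\bbE|Qa\cdot x^*|$. The limit law of that coordinate is thus symmetric, log-concave and different from $\delta_0$, so it has no atom. \qed

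\begin{thebibliography}{99}

\bibitem{AB} S.~Armstrong and A.~Bou-Rabee, \emph{Fluctuation bounds for rotationally invariant first-passage percolation}, arXiv:2610.42124.

\bibitem{AL} A.~Auffinger and O.~Louidor, \emph{Directed polymers in a random environment with heavy tails}, Comm. Pure Appl. Math. \textbf{64} (2011).

\bibitem{BW} F.~Balabdaoui and J.~A.~Wellner, \emph{Chernoff's density is log-concave}, Bernoulli \textbf{20} (2014).

\bibitem{BSS} R.~Basu, V.~Sidoravicius and A.~Sly, \emph{Rotationally invariant first passage percolation: Breaking the $n/\log n$ variance barrier}, arXiv:2604.01214.

\bibitem{BK} G.~Ben Arous and P.~Kivimae, \emph{Wandering exponents and the free energy of the high-dimensional elastic polymer}, arXiv:2605.05631.

\bibitem{Bo} C.~Borell, \emph{Convex measures on locally convex spaces}, Ark. Mat. \textbf{12} (1974).

\bibitem{BL} H.~J.~Brascamp and E.~H.~Lieb, \emph{On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation}, J. Funct. Anal. \textbf{22} (1976).

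\bibitem{Ch} S.~Chatterjee, \emph{A generalization of the Lindeberg principle}, Ann. Probab. \textbf{34} (2006).

\bibitem{DOV} D.~Dauvergne, J.~Ortmann and B.~Vir\'ag, \emph{The directed landscape}, Acta Math. \textbf{229} (2022).

\bibitem{DEP} B.~Dembin, D.~Elboim and R.~Peled, \emph{Minimal surfaces in strongly correlated random environments}, preprint (2025).

\bibitem{EKMS} W.~E, K.~Khanin, A.~Mazel and Ya.~Sinai, \emph{Invariant measures for Burgers equation with stochastic forcing}, Ann. of Math. \textbf{151} (2000).

\bibitem{Fo} H.~F\"ollmer, \emph{Time reversal on Wiener space}, Lecture Notes in Math. \textbf{1158}, Springer (1986).

\bibitem{GM} G.~Grinstein and S.-K.~Ma, \emph{Roughening and lower critical dimension in the random-field Ising model}, Phys. Rev. Lett. \textbf{49} (1982).

\bibitem{HM} B.~Hambly and J.~B.~Martin, \emph{Heavy tails in last-passage percolation}, Probab. Theory Related Fields \textbf{137} (2007).

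\bibitem{L0} H.~Lacoin, \emph{Influence of spatial correlation for directed polymers}, Ann. Probab. \textbf{39} (2011).

\bibitem{L1} H.~Lacoin, \emph{Superdiffusivity for Brownian motion in a Poissonian potential with long range correlation I: Lower bound on the volume exponent}, arXiv:1104.1944.

\bibitem{L2} H.~Lacoin, \emph{Superdiffusivity for Brownian motion in a Poissonian potential with long range correlation II: Upper bound on the volume exponent}, arXiv:1107.1106.

\bibitem{MHKZ} E.~Medina, T.~Hwa, M.~Kardar and Y.-C.~Zhang, \emph{Burgers equation with correlated noise: Renormalization-group analysis and applications to directed polymers and interface growth}, Phys. Rev. A \textbf{39} (1989).

\bibitem{OPW} F.~Otto, M.~Palmieri and C.~Wagner, \emph{On minimizing curves in a Brownian potential}, preprint (2025).

\bibitem{Pi} L.~P.~R.~Pimentel, \emph{On the location of the maximum of a continuous stochastic process}, J. Appl. Probab. \textbf{51} (2014).

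\bibitem{Pr} A.~Pr\'ekopa, \emph{On logarithmic concave measures and functions}, Acta Sci. Math. (Szeged) \textbf{34} (1973).

\bibitem{SVBO} U.~Schulz, J.~Villain, E.~Br\'ezin and H.~Orland, \emph{Thermal fluctuations in some random field models}, J. Stat. Phys. \textbf{51} (1988).

\bibitem{W1} M.~V.~W\"uthrich, \emph{Fluctuation results for Brownian motion in a Poissonian potential}, Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{34} (1998).

\bibitem{W2} M.~V.~W\"uthrich, \emph{Superdiffusive behavior of two-dimensional Brownian motion in a Poissonian potential}, Ann. Probab. \textbf{26} (1998).

\end{thebibliography}
\end{document}
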